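\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{ppn}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}

\renewcommand\epsilon\varepsilon
\renewcommand\phi\varphi
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\renewcommand\Pr{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\NN{\mathbf{N}}
\newcommand\RR{\mathbf{R}}
\newcommand\ZZ{\mathbf{Z}}
\newcommand\An{\mathbb{A}}
\newcommand\Inc{\mathcal{I}}
\newcommand\Exc{\mathcal{E}}
\newcommand\Cl{\mathcal{C}}
\newcommand\B{\mathcal{B}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator\var{Var}
\DeclareMathOperator\cov{Cov}
\DeclareMathOperator\sgn{sgn}
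\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Leb{Leb}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\title{Points of increase and Ray's theorem\\ for fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that fractional Brownian motion has points of increase if and only if its Hurst parameter $H$ exceeds $1/2$, and that its local time is almost surely positive at all levels interior to its range if and only if $H \leq 1/2$. This decides for which $H$ the theorems of Dvoretzky--Erd\H{o}s--Kakutani and of Ray hold. For $H > 1/2$ we express the Hausdorff dimension of the points of increase through a persistence exponent; this dimension lies in $[2H - 1, H)$ and equals $4 (H - 1/2)$ to first order. On the way we prove, for every $H$, that local time starts growing immediately after any stopping time, which strengthens Peyre's two-way crossing theorem.
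\end{abstract}

\section{Introduction}

\subsection{Context}

Let $(W_t)_{t \in \RR}$ be a two-sided Brownian motion on a filtered space $(\Omega, \Pr, (\B_t)_{t \in \RR})$: its increments before time $t$ are $\B_t$-measurable, and those after time $t$ are independent of $\B_t$. We fix $H \in (0, 1)$ with $H \neq 1/2$ and write $\eta \coloneqq H - 1/2$. The fractional Brownian motion (fBm) with Hurst parameter $H$ is
\begin{equation}\label{MvN}
Z_t \coloneqq C_1 \int_{\RR} K (t, s) \, dW_s, \qquad K (t, s) \coloneqq (t - s)_+^{\eta} - (-s)_+^{\eta},
\end{equation}
where powers of $0$ are $0$, and $C_1 > 0$ is such that $\var (Z_t - Z_s) = \abs{t - s}^{2H}$. Its paths are locally H\"older of every order less than $H$.

The fBm has a jointly continuous local time \cite{Berman73, GH}. That is, almost surely there are measures $L (x, \cdot)$, $x \in \RR$, such that $(x, a, b) \mapsto L (x, [a, b])$ is continuous and
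\[
\int_I f (Z_t) \, dt = \int_{\RR} f (x) L (x, I) \, dx
\]
for every interval $I$ and every Borel function $f \geq 0$.

Hausdorff dimension is denoted by $\dim$. The letters $c, C$ stand for positive constants, which may depend on $H$ and change from line to line.

\subsection{Main results}

The question studied here is whether the path of $Z$ can go through a level without lingering there. It can be made precise in two ways.

\begin{dfn}[Point of increase]
A time $t$ is a \emph{point of increase} if there is $\delta > 0$ such that $Z_{t - v} \leq Z_t \leq Z_{t + v}$ for all $v \in [0, \delta]$. The set of these times is denoted by $\Inc$.
\end{dfn}

\begin{dfn}[Exceptional level]
A level $x$ is \emph{exceptional} if there is a compact interval $I$ such that $\min_I Z < x < \max_I Z$ and $L (x, I) = 0$. The set of these levels is denoted by $\Exc$.
\end{dfn}

For ordinary Brownian motion, $\Inc$ is empty by the theorem of Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK}, and $\Exc$ is empty by the theorem of Ray \cite{Ray}. For the fBm, both sets turn out to be governed by one number.

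\begin{dfn}[Exponent of increase]
For $r \in (0, 1)$ let $\An_r \coloneqq \{u \in \RR : r \leq \abs{u} \leq 1\}$. We set
\[
\pi_{\mathrm{inc}} (r) \coloneqq \Pr \bigl(\sgn (u) Z_u > 0 \ \ \forall u \in \An_r\bigr), \qquad \theta \coloneqq \liminf_{r \to 0} \frac{\log \pi_{\mathrm{inc}} (r)}{\log r}.
\]
\end{dfn}

\begin{thm}\label{thm:main}\strut
\begin{enumerate}[(a)]
\item If $H < 1/2$, then almost surely $\Inc = \Exc = \varnothing$.
\item If $H > 1/2$, then $0 < 2H - 1 \leq 1 - \theta < H$. Almost surely, for every non-empty open interval $J$,
\[
\dim (\Inc \cap J) = 1 - \theta, \qquad \dim Z (\Inc \cap J) = \dim \Exc = \frac{1 - \theta}{H}.
\]
\item As $H \searrow 1/2$, one has $1 - \theta = 4 \eta + O (\eta^2)$.
\end{enumerate}
\end{thm}

The upper bounds rest on a statement about stopping times, which holds on both sides of $1/2$.

\begin{thm}\label{thm:stop}
For every finite stopping time $\tau$, almost surely $L (Z_\tau, [\tau, \tau + \delta]) > 0$ for all $\delta > 0$.
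\end{thm}

\begin{rmk}
For $H < 1/2$, Theorem~\ref{thm:main} describes all the level sets at once: every time $t$ is either a local extremum or belongs to the support of $L (Z_t, \cdot)$. For $H > 1/2$, Proposition~\ref{ppn:lower} and scaling show that, with positive probability, uncountably many levels are visited exactly once during $[0, 1]$. We do not determine the exact value of $\theta$.
\end{rmk}

Our starting point is the theorem of Peyre \cite{Peyre}: after any stopping time $\tau$, the fBm goes at once both above and below $Z_\tau$. This \emph{two-way crossing} property was singled out by Bender \cite{Bender} in his study of simple arbitrage, and it yields shadow prices under transaction costs \cite{CPSY}. Theorem~\ref{thm:stop} implies it, since a continuous local time vanishes at the endpoints of the range. Theorem~\ref{thm:main} says what happens when one looks at all times, stopping or not. For $H > 1/2$, one-way crossings do occur in every interval, although no stopping time can catch one.

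To our knowledge, neither of the two classical theorems had been proved or disproved for any $H \neq 1/2$. Berman \cite{Berman70} showed, for a class of Gaussian processes, that the levels of countable multiplicity are nowhere dense in the range. The uniform dimension theorem of Monrad and Pitt \cite{MP} applies to the levels where local time is positive; part~(a) shows that these are all the interior levels. Other exceptional times of the fBm are understood, notably record times \cite{BCSW} and slow points \cite{EL, KL}. The closest work in method is that of Khoshnevisan and Lee \cite{KL}, who also localise the integral \eqref{MvN} in order to run a second moment argument.

\subsection{Outline of the proof}

In \S~\ref{sec:dec} we show that \emph{arbitrary} events living on distant scales are almost independent. This generality is needed because the vanishing of a local time is not stable under small perturbations of the path. In \S~\ref{sec:stop} we prove Theorem~\ref{thm:stop}, which gives Ray's property at one fixed level. In \S~\ref{sec:exp} we compare $\theta$ with $1$, using the persistence exponents of Molchan. In \S~\ref{sec:upper} we pass from one level to all levels: an exceptional level produces a time around which the path behaves in a special way at every scale, and by \S~\ref{sec:stop} this behaviour is as unlikely as increase. In \S~\ref{sec:lower} we construct points of increase for $H > 1/2$.

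Appendix~\ref{sec:corr} contains two covariance estimates, and Appendix~\ref{sec:slope} proves part~(c) of Theorem~\ref{thm:main}.

\section{Decoupling of scales}\label{sec:dec}

\subsection{Preliminary definitions}

\begin{dfn}[Blow-up]
For $t \in \RR$ and $h > 0$, we write $Z^{t, h}_u \coloneqq h^{-H} (Z_{t + hu} - Z_t)$, $u \in \RR$. For deterministic $t$ and $h$, this process has the law of $Z$.
\end{dfn}

\begin{dfn}[Shift]
A function $g$ is a \emph{shift of norm at most $M$} if $g (u) = \cov (Z_u, G)$ for some $G$ in the Gaussian space of $W$ with $\var G \leq M^2$.
\end{dfn}

If $g$ is such a shift, the laws of $Z + g$ and $Z$ are equivalent. The Cameron--Martin formula and H\"older's inequality give
\begin{equation}\label{CM}
\Pr (Z + g \in A) \leq e^{(m - 1) M^2 / 2} \, \Pr (Z \in A)^{1 - 1/m} \qquad \text{for all } m > 1.
\end{equation}
Hence a probability of the form $r^{\beta + o (1)}$, as $r \to 0$, keeps its exponent $\beta$ under shifts of bounded norm.

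We use Slepian's inequality \cite{Slepian} in the following form. Consider finitely many jointly Gaussian, centred, continuous processes on compact sets, and assume that all the covariances between different processes are non-negative (resp.\ non-positive). Then the probability that all the processes are everywhere positive is at least (resp.\ at most) the product of the individual probabilities.

\subsection{Decoupling lemma}

Put $\kappa \coloneqq H \wedge (1 - H)$. The next two lemmas are proved in Appendix~\ref{sec:corr}.

\begin{lem}\label{lem:shift}
If $\phi$ is a $C^2$ function supported in $[-2, 2]$ and $h > 0$, then $u \mapsto h^H (\phi (u / h) - \phi (0))$ is a shift of norm at most $C \norm{\phi}_{C^2}$. The constant is bounded for $H$ in compact subsets of $(0, 1)$.
\end{lem}

\begin{lem}\label{lem:corr}
Let $h, \rho > 0$. If $V$ is a linear combination of $(Z_u)_{\abs{u} \geq h}$ and $V'$ is a linear combination of $(Z_u)_{\abs{u} \leq \rho h}$, then
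\[
\abs{\cov (V, V')} \leq C \rho^{\kappa} \norm{V}_2 \norm{V'}_2 .
\]
\end{lem}

From these we get the main tool of the article.

\begin{lem}\label{lem:dec}
There is a constant $C_2$ with the following property. Let $a \in (0, 1)$, $r \in (0, 1/2]$ and $p \coloneqq 1 + C_2 (r / a)^{\kappa}$. Then for every Borel set $A$ of continuous paths on $\An_a$, every $t \in \RR$ and every finite $I \subset \NN$,
\[
\Pr \bigl(Z^{t, r^k} \in A \ \ \forall k \in I\bigr) \leq \Pr (Z \in A)^{\abs{I} / p}.
\]
\end{lem}

\begin{proof}
Take $t = 0$, and for $k \in I$ let $V_k$ be a linear combination of $(Z_u)_{u \in r^k \An_a}$. By Lemma~\ref{lem:corr}, the correlation of $V_k$ and $V_l$ is at most $C (r^{\abs{k - l}} / a)^{\kappa}$ in absolute value when $k \neq l$. Summing a geometric series, we get for a suitable $C_2$ that
\begin{equation}\label{riesz}
\var \sum_k V_k \leq p \sum_k \var V_k .
\end{equation}
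We now apply the Gaussian Brascamp--Lieb inequality, as stated in \cite[Thm.~1(i)]{CDP}. It says that if $(\xi_k)$ are centred, jointly Gaussian vectors such that \eqref{riesz} holds whenever each $V_k$ is a linear function of $\xi_k$, then $\E \prod_k f_k (\xi_k) \leq \prod_k (\E f_k (\xi_k)^p)^{1/p}$ for all measurable $f_k \geq 0$. This proves the lemma when $A$ depends on finitely many coordinates. Any Borel set is approximated, under the law of $Z$, by such sets.
\end{proof}

\section{Local time after a stopping time}\label{sec:stop}

\subsection{Most scales are tame}

The following lemma follows the scheme of \cite{Peyre}, in which a union bound over a fine grid is paid for by a multiscale estimate.

\begin{lem}\label{lem:tame}
There is $M < \infty$ such that, almost surely, for every $t \in \RR$ and all large enough $n$, at least $3n / 4$ of the integers $k \in [0, n)$ satisfy $\sup_{[1/2, 1]} \abs{Z^{t, 2^{-k}}} \leq M$.
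\end{lem}

\begin{proof}
Let $\delta_M \coloneqq \Pr (\sup_{[1/2, 1]} \abs{Z} > M - 1)$, and apply Lemma~\ref{lem:dec} with $a = r = 1/2$. The probability that some $s \in 4^{-n} \ZZ \cap [-n, n]$ has $\sup_{[1/2, 1]} \abs{Z^{s, 2^{-k}}} > M - 1$ for at least $n / 4$ integers $k < n$ is at most $3n \, 4^n \, 2^n \, \delta_M^{n / (4p)}$. This is summable if $M$ is large. Moreover $Z$ is locally H\"older of some order $H' > H / 2$. So, if $s$ is the grid point nearest to $t$, then $\abs{Z^{t, 2^{-k}} - Z^{s, 2^{-k}}} = O (2^{nH} 4^{-nH'}) = o (1)$, uniformly on $[1/2, 1]$ and in $k < n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stop}}

As in the conditioning lemma of \cite{Peyre}, we split \eqref{MvN} at time $\tau$:
\[
Z_{\tau + v} - Z_\tau = D_v + Y_v, \qquad Y_v \coloneqq C_1 \int_0^v (v - s)^{\eta} \, dW_{\tau + s} \qquad (v \geq 0).
\]
Both paths are continuous. The drift $D$ is $\B_\tau$-measurable, and $Y$ is driven by a Brownian motion independent of $\B_\tau$.

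For a path $f$, put $\sigma_k (f) \coloneqq 2^{kH} \sup \{\abs{f_v} : 2^{-k - 1} \leq v \leq 2^{-k}\}$. By scale invariance, $(\sigma_k (Y))_k$ is stationary and integrable. By the ergodic theorem, its Ces\`aro means are bounded by a finite random variable $M'$. So at least half of the integers $k < n$ satisfy $\sigma_k (Y) \leq 2M'$. Together with Lemma~\ref{lem:tame} at $t = \tau$, this gives $\liminf_k \sigma_k (D) < \infty$ almost surely.

We may therefore condition on $\B_\tau$, and treat $D$ as a deterministic path for which $\sigma_k (D) \leq M''$ for infinitely many $k$. Let
\[
\Lambda_\delta \coloneqq \Bigl\{\limsup_{\epsilon \to 0} \, (2 \epsilon)^{-1} \Leb \{v \in [0, \delta] : \abs{D_v + Y_v} < \epsilon\} > 0\Bigr\}.
\]
By continuity of $L$, it is enough to show that $\bigcap_{\delta > 0} \Lambda_\delta$ has probability one.

Given $\delta$, choose $h = 2^{-k} \leq \delta$ with $\sigma_k (D) \leq M''$. For $\epsilon \leq 1$, set
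\[
\ell_\epsilon \coloneqq (2 \epsilon)^{-1} \Leb \{v \in [1/2, 1] : h^{-H} \abs{D_{hv} + Y_{hv}} < \epsilon\}.
\]
The process $(h^{-H} Y_{hv})_v$ has the law of $Y$. For $v \in [1/2, 1]$, the density of $Y_v$ is bounded below on $[-M'' - 1, M'' + 1]$, so $\E \ell_\epsilon \geq c (M'') > 0$. For $1/2 \leq w < v \leq 1$ one has $\var (Y_v \mid Y_w) \geq c (v - w)^{2H}$, so the density of $(Y_w, Y_v)$ is at most $C (v - w)^{-H}$. Hence $\E \ell_\epsilon^2 \leq C$. The Paley--Zygmund inequality and Fatou's lemma now give
\[
\Pr (\Lambda_\delta) \geq \Pr \bigl(\limsup_{\epsilon \to 0} \ell_\epsilon > 0\bigr) \geq c' (M'') > 0,
\]
uniformly in $\delta$. The events $\Lambda_\delta$ decrease as $\delta \searrow 0$. Their intersection thus has positive probability, and it belongs to the germ $\sigma$-field of $W_{\tau + \cdot} - W_\tau$. Blumenthal's zero--one law ends the proof. \qed

\begin{cor}\label{cor:fixed}
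For $a \in (0, 1)$, the event that $Z$ has a zero in $\An_a$ while $L (0, \An_a) = 0$ is negligible.
\end{cor}

\begin{proof}
For zeros in $[a, 1]$, apply Theorem~\ref{thm:stop} to $\tau \coloneqq 1 \wedge \inf \{u \geq a : Z_u = 0\}$, noting that $Z_1 \neq 0$ almost surely. For zeros in $[-1, -a]$, use that $(Z_{-u})_u$ has the law of $Z$.
\end{proof}

\section{The exponent of increase}\label{sec:exp}

\subsection{Two known exponents}

Molchan \cite{Molchan} proved that
\begin{equation}\label{molchan}
\Pr \bigl(\min\nolimits_\Delta Z > -r^H\bigr) = r^{\beta + o (1)} \qquad (r \to 0),
\end{equation}
with $\beta = 1 - H$ for $\Delta = [0, 1]$ and $\beta = 1$ for $\Delta = [-1, 1]$. We need this in a slightly different form.

\begin{lem}\label{lem:molchan}
As $r \to 0$,
\begin{align*}
\pi_+ (r) &\coloneqq \Pr (Z > 0 \text{ on } [r, 1]) = r^{1 - H + o (1)}, \\
\pi_{\min} (r) &\coloneqq \Pr (Z > 0 \text{ on } \An_r) = r^{1 + o (1)}.
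\end{align*}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:shift}, there is a shift equal to $r^H$ on $\An_r$ whose norm is bounded independently of $r$. So the lower bounds follow from \eqref{molchan} and \eqref{CM}. Conversely, if $Z > 0$ on $\Delta \cap \An_r$, then either $\min_\Delta Z > -r^H \log (1/r)$ or $\sup_{[-r, r]} \abs{Z} \geq r^H \log (1/r)$. The first event has probability $r^{\beta + o (1)}$ by \eqref{molchan}. The second has probability $O (r^N)$ for every $N$, by scaling and the Gaussian tail of the supremum.
\end{proof}

\subsection{Bounds on $\theta$}

\begin{ppn}\label{ppn:theta}
If $H < 1/2$, then $\theta \geq 2 (1 - H) > 1$. If $H > 1/2$, then $\pi_{\mathrm{inc}} (r) = r^{\theta + o (1)}$ and $1 - H < \theta \leq 2 (1 - H) < 1$.
\end{ppn}

\begin{proof}
For $u, v > 0$, the covariance
\begin{equation}\label{Q}
Q (u, v) \coloneqq \cov (Z_u, -Z_{-v}) = \tfrac12 \bigl((u + v)^{2H} - u^{2H} - v^{2H}\bigr)
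\end{equation}
has the sign of $\eta$. By Slepian's inequality, $\pi_{\mathrm{inc}} \leq \pi_+^2$ if $H < 1/2$, and $\pi_{\mathrm{inc}} \geq \pi_+^2$ if $H > 1/2$. This compares $\theta$ with $2 (1 - H)$.

Assume now $H > 1/2$. All the covariances of $(\sgn (u) Z_u)_u$ are then non-negative, so $\pi_{\mathrm{inc}} (r r') \geq \pi_{\mathrm{inc}} (r) \pi_{\mathrm{inc}} (r')$. By Fekete's lemma, the lower limit defining $\theta$ is a limit.

It remains to see that $\theta > 1 - H$. Write $U_k \coloneqq 2^{kH} Z_{2^{-k}} = \Gamma_k + N_k$, where $N_k$ is the contribution of $[2^{-k - 1}, 2^{-k}]$ to the integral \eqref{MvN}. Then $\Gamma_k$ is $\B_{2^{-k - 1}}$-measurable and $N_k$ is independent of $\B_{2^{-k - 1}}$. The $N_k$ are i.i.d.\ non-degenerate Gaussian variables.

Let $G_n$ be the event that $\Gamma_k \leq 2M$ for at least $n / 2$ integers $k < n$. Outside $G_n$, one of the inequalities $U_k > M$ and $N_k < -M$ holds at least $n / 4$ times. So, by Lemma~\ref{lem:dec}, we can fix $M$ such that $\Pr (G_n^c) \leq 4^{-n}$ for all $n$. Put $b \coloneqq \Pr (N_0 > -2M) < 1$. On $\{\Gamma_k \leq 2M\}$ we have $\Pr (U_k > 0 \mid \B_{2^{-k - 1}}) \leq b$. Integrating out the factors $k = 0, 1, \ldots$ in turn, we get
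\[
\E \Bigl(\prod_{k < n} \one_{U_k > 0} \, b^{-\one_{\Gamma_k \leq 2M}} \Bigm| \B_0\Bigr) \leq 1.
\]
The constraint on negative times in $\pi_{\mathrm{inc}} (2^{-n})$ is $\B_0$-measurable and has probability $\pi_+ (2^{-n})$. Hence $\pi_{\mathrm{inc}} (2^{-n}) \leq 4^{-n} + b^{n / 2} \pi_+ (2^{-n})$, which gives $\theta > 1 - H$.
\end{proof}

\section{From one level to all levels}\label{sec:upper}

\subsection{Clean crossings}

Local extrema carry no local time, and they exist for every $H$. So, given an exceptional level, we must select a time at which this level is really crossed, and crossed at every scale.

\begin{dfn}[Clean crossing]\label{dfn:clean}
A time $t$ is a \emph{clean crossing} if there is $\delta > 0$ such that:
\begin{enumerate}
\item $L (Z_t, [t - \delta, t + \delta]) = 0$;
\item for all $h \in (0, \delta]$, each of the sets $\{Z \geq Z_t\}$ and $\{Z \leq Z_t\}$ has measure at least $h / 4$ in $[t - h, t + h]$.
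\end{enumerate}
The set of clean crossings is denoted by $\Cl$.
\end{dfn}

\begin{lem}\label{lem:incl}
Almost surely, $\Inc \subset \Cl$ and $Z (\Inc) \subset \Exc \subset Z (\Cl)$.
\end{lem}

\begin{proof}
If $Z$ stays on one side of a level $x$ during an interval $I$, then $L (x, I) = 0$ by continuity in $x$. Applying this on each side of a point of increase gives $\Inc \subset \Cl$. It also gives $Z (\Inc) \subset \Exc$, as $Z$ is constant on no interval.

For the last inclusion we use a classical argument on densities of sets (see Kolyada \cite{Kolyada}). Let $x$ be exceptional for the interval $I$. Call a compact interval \emph{balanced} if $\{Z > x\}$ fills exactly half of it. The interior of $I$ contains two compact intervals of equal length on which $Z > x$ and $Z < x$ respectively. Sliding one onto the other, we meet a balanced interval $I_0$. If $I_n$ is balanced, then sliding its left half onto its right half, we meet a balanced interval $I_{n + 1} \subset I_n$ of half the length.

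Let $t$ be the common point of the $I_n$. It is interior to $I$, and $Z_t = x$ by continuity, so the first condition of Definition~\ref{dfn:clean} holds. For $h \leq \abs{I_0}$, the interval $[t - h, t + h]$ contains some $I_n$ of length at least $h / 2$, which gives the second condition.
\end{proof}

\subsection{Reformulation of the upper bounds}

\begin{ppn}\label{ppn:upper}
Almost surely, $\Cl = \varnothing$ if $\theta > 1$, and $\dim \Cl \leq 1 - \theta$ otherwise.
\end{ppn}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and of the upper bounds in (b), from Proposition~\ref{ppn:upper}]
Combine it with Proposition~\ref{ppn:theta} and Lemma~\ref{lem:incl}. For the levels, use that H\"older continuity gives
\begin{equation}\label{holder}
\dim Z (F) \leq H^{-1} \dim F \qquad \text{for all } F \subset \RR .
\end{equation}
\end{proof}

\subsection{Counting clean crossings}

\begin{proof}[Proof of Proposition~\ref{ppn:upper}]
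By stationarity of the increments, it is enough to consider $\Cl \cap [0, 1]$. Fix $\gamma > 1$ and $\theta_0 \in (0, \theta)$. Choose $\rho \in (0, 1)$ with $1 + C_2 \rho^{\kappa} \leq \gamma$. Then choose $a < 1/16$ so small that
\[
2 \pi_{\mathrm{inc}} (a) < r^{\theta_0}, \qquad \text{where } r \coloneqq \rho a .
\]

\emph{One scale.} For $\epsilon \geq 0$, let $A_\epsilon$ be the Borel set of continuous paths $f$ on $\An_a$ such that $\min f \leq \epsilon$, $\max f \geq -\epsilon$, and $f$ has a continuous occupation density which vanishes somewhere in $[-\epsilon, \epsilon]$. These sets decrease to $A_0$ as $\epsilon \searrow 0$.

On the event $\{Z \in A_0\}$, Corollary~\ref{cor:fixed} shows that $Z$ almost surely has no zero in $\An_a$. It then has a constant sign on each half of $\An_a$, and the two signs are opposite since $\min Z \leq 0 \leq \max Z$ there. Thus $\Pr (Z \in A_0) \leq 2 \pi_{\mathrm{inc}} (a)$, and we can fix $\epsilon > 0$ such that $\Pr (Z \in A_\epsilon) \leq r^{\theta_0}$.

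\emph{Many scales.} Say that $s \in r^{\gamma n} \ZZ \cap [0, 1]$ is \emph{$n$-marked} if $Z^{s, r^k} \in A_\epsilon$ for all integers $k \in [\sqrt{n}, n)$. By Lemma~\ref{lem:dec}, the number $\mathcal{N}_n$ of $n$-marked points satisfies
\begin{equation}\label{count}
\E \mathcal{N}_n \leq 2 r^{-\gamma n} \, r^{\theta_0 (n - \sqrt{n} - 1) / \gamma} = r^{-n (\gamma - \theta_0 / \gamma + o (1))}.
\end{equation}

\emph{Covering.} Let $t \in \Cl \cap [0, 1]$, with $\delta$ as in Definition~\ref{dfn:clean}, and let $s$ be the last point of $r^{\gamma n} \ZZ$ not exceeding $t$. We claim that $s$ is $n$-marked for all large $n$. Let $h = r^k$ with $\sqrt{n} \leq k < n$, and put $y \coloneqq h^{-H} (Z_t - Z_s)$. Note that $\abs{t - s} \leq h / 2$. For $n$ large, the following facts hold for all such $k$.
\begin{itemize}
\item We have $\abs{y} \leq \epsilon$, because $Z$ is locally H\"older of some order larger than $H / \gamma$.
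\item The set $s + h \An_a$ lies in $[t - \delta, t + \delta]$. So the occupation density of $Z^{s, h}$ on $\An_a$ at the level $y$, which is $h^{H - 1} L (Z_t, s + h \An_a)$, vanishes.
\item The set $s + h \An_a$ covers $[t - h / 2, t + h / 2]$ up to a set of measure at most $2ah < h / 8$. So it meets both $\{Z \geq Z_t\}$ and $\{Z \leq Z_t\}$. In other words, $\min_{\An_a} Z^{s, h} \leq y \leq \max_{\An_a} Z^{s, h}$.
\end{itemize}
Hence $Z^{s, h} \in A_\epsilon$, as claimed.

Let $\alpha \geq 0$ be larger than $\gamma - \theta_0 / \gamma$. By \eqref{count}, $\sum_n \mathcal{N}_n r^{\alpha n} < \infty$ almost surely. If $\theta > 1$, we can choose $\gamma$ and $\theta_0$ so that $\alpha = 0$ is allowed. Then $\mathcal{N}_n = 0$ for large $n$, and $\Cl \cap [0, 1]$ is empty. In any case, for each $n_0$, the intervals of radius $r^n$ around the $n$-marked points, $n \geq n_0$, cover $\Cl \cap [0, 1]$. So this set has dimension at most $\alpha$. We conclude by letting $\gamma \searrow 1$ and $\theta_0 \nearrow \theta$.
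\end{proof}

\section{Construction of points of increase}\label{sec:lower}

Throughout this section, $H > 1/2$.

\subsection{Reformulation of the lower bounds}

\begin{ppn}\label{ppn:lower}
Let $0 < \alpha < 1 - \theta$. There is $c_* > 0$ such that, with positive probability, some compact set $F \subset [0, 1/2]$ with $\dim F \geq \alpha$ satisfies
\begin{equation}\label{steep}
\sgn (u) (Z_{t + u} - Z_t) \geq c_* \abs{u}^H \qquad \text{for all } t \in F \text{ and } \abs{u} \leq 1/2 .
\end{equation}
\end{ppn}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:main}(b), from Proposition~\ref{ppn:lower}]
By \eqref{steep}, $F \subset \Inc$ and $\abs{Z_t - Z_{t'}} \geq c_* \abs{t - t'}^H$ on $F$, so that $\dim Z (F) \geq \alpha / H$. Consider the events
\[
E_h \coloneqq \{\dim Z (\Inc \cap (0, h)) \geq \alpha / H\}, \qquad h > 0.
\]
They increase with $h$, and by scaling they all have the same positive probability. So they coincide up to null sets, and $E_1$ is invariant under the maps $Z \mapsto Z^{0, h}$. This flow is Gaussian and its correlations tend to zero (Lemma~\ref{lem:corr}), so it is mixing. Therefore $\Pr (E_h) = 1$ for all $h$. By stationarity of the increments, we may replace $(0, h)$ by any interval with rational endpoints. Finally let $\alpha \nearrow 1 - \theta$, and use \eqref{holder} and $Z (\Inc) \subset \Exc$.
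\end{proof}

\subsection{One layer of noise}

Since $\eta > 0$, the kernel $K (u, s)$ has the sign of $u$. For $0 \leq a < b \leq \infty$ we define the \emph{layer}
\[
X_t^{a, b} (u) \coloneqq C_1 \int_{a < \abs{s} \leq b} \abs{K (u, s)} \, dW_{t + s},
\]
and we omit $t$ when it is $0$. Layers add up, and $X_t^{0, \infty} (u) = \sgn (u) (Z_{t + u} - Z_t)$. The increments of a layer in $u$ have variances bounded by those of $Z$; we take versions continuous in $u$.

We shall ask each layer separately to be non-negative for \emph{all} $u$. These requirements are exactly independent. The next lemma says that they cost no more, at the level of exponents, than the requirement on the sum.

\begin{lem}\label{lem:layer}
For every $\theta' > \theta$ there are $r \in (0, 1/2]$ and $c_* > 0$ such that
\[
q \coloneqq \Pr \bigl(X^{r, 1} \geq 0 \text{ on } \RR, \text{ and } X^{r, 1} (u) \geq c_* \abs{u}^H \text{ on } \An_r\bigr) \geq r^{\theta'}.
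\]
Moreover, $q_0 \coloneqq \Pr (X^{1, \infty} \geq 0 \text{ on } [-1/2, 1/2]) > 0$.
\end{lem}

Its proof uses an elementary estimate.

\begin{lem}\label{lem:pos}
Let $\xi$ be a continuous centred Gaussian process on a compact interval of length at most $1$, with non-negative covariances. If $\var \xi_v \geq 1 / M$ and $\var (\xi_v - \xi_w) \leq M \abs{v - w}$ for all $v, w$, then $\Pr (\min \xi > 0) \geq c (M) > 0$.
\end{lem}

\begin{proof}
Consider a subinterval starting at $w$, of length at most $\delta \coloneqq (20 M)^{-2}$. Comparison with Brownian motion (the Sudakov--Fernique inequality) gives $\E \max_v (\xi_w - \xi_v) \leq \sqrt{M \delta}$ there. So this maximum exceeds $M^{-1/2}$ with probability at most $0.05$, whereas $\Pr (\xi_w > M^{-1/2}) > 0.15$. Thus $\xi$ is positive on the subinterval with probability at least $0.1$. Slepian's inequality allows us to multiply these bounds.
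\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Fix $\epsilon \in (0, 1/2)$ and let $r \to 0$. We cut the line into four zones.

\emph{Bulk: $r^{1 - \epsilon} \leq \abs{u} \leq r^{\epsilon}$.} Put $\delta \coloneqq r^{\epsilon (1 - H) / 2}$ and $R \coloneqq X^{0, r} + X^{1, \infty}$. In the bulk, $R$ is smooth. The quantity $\abs{K (u, s)} + \abs{u \, \partial_u K (u, s)}$ is at most $C \abs{u}^{\eta}$ for $\abs{s} \leq r$, and at most $C \abs{u} \abs{s}^{\eta - 1}$ for $\abs{s} > 1$. Hence
\[
\norm{R (u)}_2 + \abs{u} \, \norm{R' (u)}_2 \leq C \bigl(r^{1/2} \abs{u}^{\eta} + \abs{u}\bigr) \leq C \delta^2 \abs{u}^H .
\]
Integrating the derivative of $R (u) / \abs{u}^H$, we see that the supremum of $\abs{R (u)} / \abs{u}^H$ over the bulk is $O (\delta^2 \log (1/r))$ in every $L^m$. So it exceeds $\delta$ with probability $O (r^N)$, for every $N$.

Next, let
\[
G \coloneqq 2 \delta \sum_{0 \leq j \leq 1 + \log_2 (1/r)} 2^{jH} (Z_{2^{-j}} - Z_{-2^{-j}}),
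\]
so that $\norm{G}_2 \to 0$. Every term of $\sgn (u) \cov (Z_u, G)$ is non-negative. For $u \in \An_r$, the term with $2^{-j} \leq \abs{u} < 2^{-j + 1}$ is at least $2 \delta \, 2^{-jH} \geq \delta \abs{u}^H$. By \eqref{CM} and Proposition~\ref{ppn:theta}, the event that $X^{0, \infty} (u) > \delta \abs{u}^H$ on $\An_r$ therefore has probability $r^{\theta + o (1)}$. As $X^{r, 1} = X^{0, \infty} - R$, we obtain
\[
\Pr (X^{r, 1} > 0 \text{ on the bulk}) \geq r^{\theta + o (1)}.
\]

In the three other zones we apply Lemma~\ref{lem:pos}, with $M$ depending on $H$ only.

\emph{Margins: $r / 2 \leq \abs{u} \leq r^{1 - \epsilon}$ or $r^{\epsilon} \leq \abs{u} \leq 2$.} This zone is covered by $4 \epsilon \log_2 (1/r) + O (1)$ intervals $\pm [h, 2h]$ with $r / 2 \leq h \leq 1$. For each of them take $\xi_v \coloneqq h^{-H} X^{r, 1} (\pm hv)$, $v \in [1, 2]$. The bound on increments holds because $2H > 1$. For the variance, let $w$ be the point of $[r, 1/2]$ nearest to $h$. Then $w / h \in [1/2, 2]$, and $\abs{K (\pm hv, s)} \geq c h^{\eta}$ for $s \in [-2w, -w]$. Hence $\var \xi_v \geq c$.

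\emph{Centre: $0 < \abs{u} \leq r / 2$.} On $[-r / 2, r / 2]$, the function $\sgn (u) X^{r, 1} (u)$ vanishes at $0$ and has derivative
\[
T (u) \coloneqq C_1 \eta \int_{r < \abs{s} \leq 1} (u - s)_+^{\eta - 1} \, dW_s .
\]
It is enough that $T$ be positive there. We take $\xi_v \coloneqq r^{1 - H} T (rv)$, $\abs{v} \leq 1/2$. Its variance $C_1^2 \eta^2 \int_1^{1/r} (v + s)^{2 \eta - 2} ds$ is bounded below, and the variance of its derivative is bounded above.

\emph{Far zone: $\abs{u} \geq 2$.} The layer $X^{r, 1}$ is constant on $(-\infty, -1]$, and has derivative $T$ on $[2, \infty)$. Given positivity on the margins, it is enough that $T > 0$ on $[2, \infty)$. We take
\[
\xi_v \coloneqq C_1 \eta \int_{r < \abs{s} \leq 1} (1 - sv)^{\eta - 1} \, dW_s, \qquad v \in [0, 1/2],
\]
which equals $v^{\eta - 1} T (1/v)$ for $v > 0$.

All the processes above are Wiener integrals of non-negative kernels. By Slepian's inequality,
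\[
\Pr (X^{r, 1} (u) > 0 \ \ \forall u \neq 0) \geq r^{\theta + C \epsilon + o (1)},
\]
with $C$ independent of $\epsilon$. For $\epsilon$ and then $r$ small enough, this exceeds $r^{\theta'}$. Since $\An_r$ is compact, the bound on $q$ follows by taking $c_*$ small. The claim on $q_0$ is proved as for the centre.
\end{proof}

\subsection{Final computations: the second moment}

\begin{proof}[Proof of Proposition~\ref{ppn:lower}]
Choose $\theta' \in (\theta, 1 - \alpha)$, and take $r, c_*, q, q_0$ from Lemma~\ref{lem:layer}. Let $B_k (t)$ be the event that $X_t^{r^{k + 1}, r^k} (u)$ is non-negative on $\RR$ and at least $c_* \abs{u}^H$ on $r^k \An_r$. By scaling, $\Pr (B_k (t)) = q$. This event depends only on the noise $dW_s$ for $r^{k + 1} < \abs{s - t} \leq r^k$.

Say that $t \in r^n \ZZ \cap [0, 1/2]$ is \emph{$n$-good} if $X_t^{1, \infty} \geq 0$ on $[-1/2, 1/2]$ and $B_0 (t), \ldots, B_{n - 1} (t)$ all occur. This has probability $q_0 q^n$. Summing the layers, an $n$-good point satisfies
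\begin{equation}\label{good}
\sgn (u) (Z_{t + u} - Z_t) \geq c_* \abs{u}^H - \abs{X_t^{0, r^n} (u)} \qquad \text{for } r^n \leq \abs{u} \leq 1/2 .
\end{equation}
For fixed $u$, the variable $X_t^{0, r^n} (u)$ is Gaussian with variance $O (r^n)$. By the Borel--Cantelli lemma, almost surely, for every rational $u$, the last term of \eqref{good} tends to $0$ uniformly over the grid. So any limit of $n$-good points, with $n \to \infty$, satisfies the inequality \eqref{steep} for rational $u$, and then for all $\abs{u} \leq 1/2$ by continuity.

Let $t \neq t'$ be grid points, with $r^{m + 1} < \abs{t - t'} \leq r^m$. Since $r \leq 1/2$,
\[
\{s : \abs{s - t'} \leq r^{m + 2}\} \subset \{s : r^{m + 2} < \abs{s - t} \leq r^{m - 1}\}.
\]
So the events $B_k (t')$ with $k \geq m + 2$ and $B_k (t)$ with $\abs{k - m} \geq 2$ are all independent, and
\[
\Pr (t \text{ and } t' \text{ are $n$-good}) \leq q^{2n - m - 5} \leq q^{2n - 5} \abs{t - t'}^{-\theta'}.
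\]
Let $\mu_n$ give mass $r^n q^{-n}$ to each $n$-good point. Then $\E \mu_n (\RR) \geq q_0 / 2$, and
\[
\E \iint \frac{\mu_n (dt) \, \mu_n (dt')}{(\abs{t - t'} \vee r^n)^{\alpha}} \leq q^{-5} r^{2n} \sum_{t \neq t'} \abs{t - t'}^{-\theta' - \alpha} + r^{n (1 - \theta' - \alpha)} .
\]
This is bounded in $n$, since $\theta' + \alpha < 1$. The double integral dominates $\mu_n (\RR)^2$. By the inequalities of Paley--Zygmund and Markov, there is thus $M < \infty$ such that, with probability bounded below in $n$, the mass of $\mu_n$ is at least $q_0 / 4$ and the double integral is at most $M$.

By Fatou's lemma, with positive probability this happens for infinitely many $n$. Along a subsequence of these, $\mu_n$ converges weakly to a measure $\mu \neq 0$ with $\iint \abs{t - t'}^{-\alpha} \mu (dt) \mu (dt') \leq M$. Its support $F$ has dimension at least $\alpha$ by Frostman's criterion, and it consists of limits of $n$-good points.
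\end{proof}

This completes the proof of parts (a) and (b) of Theorem~\ref{thm:main}.

\appendix

\section{Correlations between distant scales}\label{sec:corr}

For a finitely supported signed measure $\mu$ on $\RR \smallsetminus \{0\}$, we write $Z (\mu) \coloneqq \int Z_u \, \mu (du)$. By the Riesz representation theorem, a function $g$ with $g (0) = 0$ is a shift of norm at most $M$ if and only if $\abs{\int g \, d\mu} \leq M \norm{Z (\mu)}_2$ for all such $\mu$.

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
By scaling, take $h = 1$. Put $\psi (\zeta) \coloneqq \int (e^{i \zeta u} - 1) \mu (du)$. The spectral representation of the fBm and Fourier inversion give
\[
\norm{Z (\mu)}_2^2 = c_H \int \abs{\psi (\zeta)}^2 \abs{\zeta}^{-1 - 2H} d\zeta, \qquad \int (\phi - \phi (0)) \, d\mu = \frac{1}{2 \pi} \int \hat\phi (\zeta) \psi (\zeta) \, d\zeta,
\]
where $c_H$ is positive and continuous in $H$. The Cauchy--Schwarz inequality concludes, since
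\[
\int \abs{\hat\phi}^2 \abs{\zeta}^{1 + 2H} d\zeta \leq \int \abs{\hat\phi}^2 (1 + \zeta^4) \, d\zeta \leq C \norm{\phi}_{C^2}^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
We may assume $h = 1$ and $\rho \leq 1/16$. Write $V = Z (\mu)$, $V' = Z (\mu')$ and $\Sigma (u, v) \coloneqq \cov (Z_u, Z_v)$. Fix a smooth function $\chi$, supported in $\{1/2 \leq \abs{u} \leq 2\}$, with $\sum_{j \in \ZZ} \chi (2^{-j} u) = 1$ for $u \neq 0$. For $\abs{u} \geq 1$ and $0 < \abs{v} \leq \rho$, homogeneity gives
\[
\Sigma (u, v) = \sum_{j \geq 0} \ \sum_{l : \, 2^l < 2 \rho} 2^{jH} 2^{lH} \Phi_{j - l} (2^{-j} u, 2^{-l} v),
\]
where $\Phi_m (u, v) \coloneqq 2^{mH} \chi (u) \chi (v) \Sigma (u, 2^{-m} v)$. Only indices $m \geq 4$ occur. On the support of $\chi \otimes \chi$, the function
\[
2 \Sigma (u, 2^{-m} v) = 2^{-2mH} \abs{v}^{2H} + \bigl(\abs{u}^{2H} - \abs{u - 2^{-m} v}^{2H}\bigr)
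\]
is $O (2^{-2mH} + 2^{-m})$, and so are its derivatives of order at most two in each variable. The same derivatives of $\Phi_m$ are therefore $O (2^{-\kappa m})$.

By Lemma~\ref{lem:shift} in the variable $v$, the function $u \mapsto \int 2^{lH} \Phi_m (u, 2^{-l} v) \, \mu' (dv)$ has $C^2$ norm at most $C 2^{-\kappa m} \norm{V'}_2$. Applying that lemma again in the variable $u$, we get
\[
\abs{\cov (V, V')} \leq C \norm{V}_2 \norm{V'}_2 \sum_{j \geq 0} \ \sum_{l : \, 2^l < 2 \rho} 2^{-\kappa (j - l)} \leq C \rho^{\kappa} \norm{V}_2 \norm{V'}_2 . \qedhere
\]
\end{proof}

\section{The exponent near $H = 1/2$}\label{sec:slope}

Here we prove Theorem~\ref{thm:main}(c). We take $\eta > 0$ small, and in this appendix the constants do \emph{not} depend on $H$. We will show that, to first order, the correlation between past and future has opposite effects on $\log \pi_{\mathrm{inc}}$ and on $\log \pi_{\min}$.

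Let $r < 1/e$ be small enough that $\pi_+ (r) \geq r$, put $n \coloneqq \log (1/r)$, and let $S \subset [r, 1]$ be finite. The vectors $(Z_u)_{u \in S}$ and $(-Z_{-u})_{u \in S}$ have the same invertible covariance matrix $\Sigma$. Their cross-covariance matrix $Q$ is given by \eqref{Q}. Put $\mathbf{M} \coloneqq \Sigma^{-1/2} Q \Sigma^{-1/2}$.

\begin{lem}\label{lem:M}
The matrix $\mathbf{M}$ is positive semi-definite. Its operator norm is at most $C \eta$, and $\tr \mathbf{M}^2 \leq C \eta^2 n$.
\end{lem}

\begin{proof}
We have $\partial_u \partial_v Q = 2 H \eta (u + v)^{2H - 2}$. Writing this power as a Laplace transform and integrating,
\[
Q (u, v) = \frac{2 H \eta}{\Gamma (2 - 2H)} \int_0^\infty e_\lambda (u) e_\lambda (v) \frac{d\lambda}{\lambda}, \qquad e_\lambda (u) \coloneqq \lambda^{-H} (1 - e^{-\lambda u}).
\]
This gives positivity. Next, let $O_\lambda \coloneqq \sqrt{\lambda} \int_{-\infty}^0 e^{\lambda s} dW_s$. From \eqref{MvN} one computes
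\begin{equation}\label{OU}
\cov (-Z_{-u}, O_\lambda) = C_1 \Gamma (1 + \eta) \, e_\lambda (u) \qquad (u > 0).
\end{equation}
The covariance $\cov (O_\lambda, O_{\lambda'}) = \sqrt{\lambda \lambda'} / (\lambda + \lambda')$ has integral $\pi$ against $d\lambda' / \lambda'$. By Schur's test, $\int \cov (V, O_\lambda)^2 \, d\lambda / \lambda \leq \pi \var V$ for every square-integrable $V$. Hence $Q \leq C \eta \Sigma$ as quadratic forms, which bounds the operator norm.

Finally, $\tr \mathbf{M} \leq C \eta \int w_\lambda^2 \, d\lambda / \lambda$, where $w_\lambda$ is the supremum of $\abs{\int e_\lambda \, d\mu} / \norm{Z (\mu)}_2$ over the measures $\mu \neq 0$ on $S$. By \eqref{OU}, $w_\lambda \leq C$. Moreover, on $S$,
\[
e_\lambda (u) = \sum_{r / 2 < 2^j < 2} 2^{jH} (\chi \, e_{2^j \lambda}) (2^{-j} u),
\]
with $\chi$ as in Appendix~\ref{sec:corr}. On $(0, \infty)$, the $C^2$ norm of $\chi \, e_x$ is at most $C (x^{1 - H} \wedge x^{-H})$. So Lemma~\ref{lem:shift} gives $w_\lambda \leq C \lambda^{1 - H}$ and $w_\lambda \leq C (r \lambda)^{-H}$. It follows that $\tr \mathbf{M} \leq C \eta n$, and $\tr \mathbf{M}^2 \leq \norm{\mathbf{M}} \tr \mathbf{M} \leq C \eta^2 n$.
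\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $\mathsf{g}$ be the standard Gaussian measure on $\RR^S$, and let $A$ be the convex set of those $x$ for which $\Sigma^{1/2} x$ has positive entries. Put $P_0 \coloneqq \mathsf{g} (A) \geq r$. Let $\nu$ be $\mathsf{g}$ conditioned on $A$, and let $m$ be its mean.

By Pr\'ekopa's theorem \cite{Prekopa}, $y \mapsto \log \mathsf{g} (A - y)$ is concave. Its gradient at $0$ is $m$. Thus
\begin{equation}\label{subg}
\int e^{\langle y, x \rangle} \nu (dx) = e^{\abs{y}^2 / 2} \, \frac{\mathsf{g} (A - y)}{P_0} \leq e^{\langle y, m \rangle + \abs{y}^2 / 2}.
\end{equation}
In particular, the covariance matrix of $\nu$ is at most the identity $\mathbf{I}$. Taking $y = m$ in the equality and using Jensen's inequality, we also get $\abs{m}^2 \leq 2 \log (1 / P_0) \leq 2n$.

Let $P_\pm$ be the probability that $Z_u > 0$ and $\mp Z_{-u} > 0$ for all $u \in S$. With $\mathbf{N} \coloneqq \mathbf{M} (\mathbf{I} - \mathbf{M}^2)^{-1}$, the formula for Gaussian densities reads
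\[
\frac{P_\pm}{P_0^2} = \det (\mathbf{I} - \mathbf{M}^2)^{-1/2} \iint e^{\pm \langle x, \mathbf{N} x' \rangle - \frac12 \langle x, \mathbf{M} \mathbf{N} x \rangle - \frac12 \langle x', \mathbf{M} \mathbf{N} x' \rangle} \nu (dx) \, \nu (dx').
\]
By Jensen's inequality, the double integral is at least
\[
\exp \bigl(\pm \langle m, \mathbf{N} m \rangle - \langle m, \mathbf{M} \mathbf{N} m \rangle - \tr \mathbf{M} \mathbf{N}\bigr).
\]
For an upper bound, drop the two non-positive terms in the exponent. By \eqref{subg}, used in $x$ and then in $x'$, the remaining integral can only increase if $\nu$ is replaced by the Gaussian law with mean $m$ and covariance $\mathbf{I}$. After diagonalising $\mathbf{N}$, the resulting Gaussian integral equals
\[
\det (\mathbf{I} - \mathbf{N}^2)^{-1/2} \exp \bigl(\pm \langle m, \mathbf{N} (\mathbf{I} \mp \mathbf{N})^{-1} m \rangle\bigr).
\]
By Lemma~\ref{lem:M} and $\abs{m}^2 \leq 2n$, these two bounds yield
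\[
\log P_\pm = 2 \log P_0 \pm \langle m, \mathbf{N} m \rangle + O (\eta^2 n),
\]
uniformly in $S$. The term $\langle m, \mathbf{N} m \rangle$ disappears when we add the two relations.

Now let $S$ increase to a dense subset of $[r, 1]$. Then $P_+$, $P_-$ and $P_0$ tend to $\pi_{\mathrm{inc}} (r)$, $\pi_{\min} (r)$ and $\pi_+ (r)$. Indeed, there are shifts equal to $1$ and to $\sgn$ on $\An_r$, so the laws of the three minima involved are equivalent to their translates, and have no atom. Hence
\[
\log \pi_{\mathrm{inc}} (r) + \log \pi_{\min} (r) = 4 \log \pi_+ (r) + O \bigl(\eta^2 \log (1/r)\bigr).
\]
Divide by $\log r$ and let $r \to 0$. By Lemma~\ref{lem:molchan}, $\theta + 1 = 4 (1 - H) + O (\eta^2)$, that is, $1 - \theta = 4 \eta + O (\eta^2)$.
\end{proof}

\end{document}
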